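\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Lie}{Lie}
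\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}

\title[Congruence subgroups of quaternionic hyperbolic lattices]{On the congruence subgroup problem for quaternionic hyperbolic lattices with maximal parahoric level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact congruence lattice in $\Sp(n-1,1)$, $n\ge5$, whose level above an odd prime $p$ is a suitable maximal parahoric subgroup. We prove that the image of the congruence kernel in any finite quotient of $\Gamma$ of order prime to $p$ has order at most $2$. The quotient need not be solvable, the level away from $p$ is arbitrary, and every commensurability class of cocompact lattices contains such groups. The proof uses the basic loci of unitary Shimura varieties with maximal parahoric level.
\end{abstract}

\maketitle
\tableofcontents

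\section{Introduction}

\subsection{Introduction}

\subsubsection{Background}
The \emph{congruence subgroup problem} asks whether the finite quotients of an arithmetic group come from reduction modulo integers, up to a bounded error. Serre \cite{Ser} expected a positive answer in higher rank and a negative one in rank one. For the standard lattices in $\SO(m,1)$ and $\SU(m,1)$ the answer is indeed negative, because they have congruence subgroups with positive first Betti number \cite{Mil,Kaz}. This argument is unavailable for $\Sp(m,1)$, $m\ge2$, whose lattices have property (T) and are superrigid \cite{Cor,GS}.

Lubotzky \cite{Lub} observed that a positive answer for a cocompact lattice in $\Sp(m,1)$ would produce a hyperbolic group that is not residually finite. Such a group has recently been announced in \cite{OAI}. The closest published positive result in rank one that we know concerns a single prime: Boston and Ellenberg \cite{BE} showed that an arithmetic Kleinian group studied by Calegari and Dunfield \cite{CD} has a $3$-adic analytic pro-$3$ completion.

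Our approach comes from the Kudla--Rapoport program. Cho, He and Zhang \cite{CHZ} reduced the Kudla--Rapoport conjecture on the unitary Rapoport--Zink space $\cN_n^{[h]}$ of maximal parahoric level to a statement about curves on its Bruhat--Tits strata. Luo \cite{Luo} then proved the conjecture by a global method. Here we study coverings of the same strata. For $2\le h\le n-2$ the strata are simply connected, and they control all coverings of the corresponding Shimura variety whose Galois group has order prime to $p$. A quaternionic hyperbolic manifold has no reduction modulo $p$, but it contains enough of these Shimura varieties to inherit the conclusion.

\subsubsection{The congruence subgroup property away from $p$}\label{sec:setup}
Let $F_0\ne\Q$ be a totally real field. Let $D$ be a totally definite quaternion algebra over $F_0$, with a maximal order $O_D$. Let $W$ be a hermitian $D$-space of dimension $n\ge5$, of signature $(n-1,1)$ at one real place and positive definite at the others. Its isometry group $G$ is simply connected of type $C_n$. Up to commensurability and conjugation, the arithmetic subgroups of such groups are exactly the cocompact lattices in $\Sp(n-1,1)$, by \cite{Cor,GS}.

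Let $p$ be an odd prime, unramified in $F_0$, such that $D$ splits at all places above $p$. Let $v\mid p$ be a place with $F_{0,v}=\Q_p$. Fix an integer $h$ with $2\le h\le n-2$. Let $L\subset W$ be an integral $O_D$-lattice such that
\begin{itemize}
\item $L_v$ has Gram matrix $\mathrm{Diag}(1^{n-h},p^h)$, with $n-h$ entries $1$ and $h$ entries $p$;
\item $L_w$ is unimodular for the other places $w\mid p$.
\end{itemize}
The stabilizer of $L_v$ is a maximal parahoric subgroup of $G(F_{0,v})\simeq\Sp_{2n}(\Q_p)$. For every $W$, such data exist for all sufficiently large primes $p$ that split in $F_0$. Put
\[
\Gamma(N)=\{\gamma\in G(F_0)\mid(\gamma-1)L\subset NL\}.
\]

\begin{theorem}[\S\ref{sec:proof}]\label{thm:main}
Let $N$ be prime to $p$, and let $\varphi:\Gamma(N)\to Q$ be a homomorphism to a finite group of order prime to $p$. Then $\varphi(\Gamma(N'))$ has order at most $2$ for some multiple $N'$ of $N$.
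\end{theorem}

The number $2$ is the number of roots of unity in $F_0$, which is the usual bound for a metaplectic kernel.

\begin{corollary}\label{cor:main}
Let $N$ be prime to $p$, and let $K(N)$ be the closure of $\Gamma(N)$ in $G(\A_f)$.
\begin{enumerate}
\item Every subgroup of $\Gamma(N)$ of index less than $p$ contains a subgroup of index at most $2$ in a congruence subgroup.
\item For every prime $\ell\ne p$, the pro-$\ell$ completion of $\Gamma(N)$ is $\ell$-adic analytic. For odd $\ell$ it is the maximal pro-$\ell$ quotient of $K(N)$.
\item We have $H_1(\Gamma(N),\Z[1/2p])\simeq K(N)^{\mathrm{ab}}\otimes\Z[1/2p]$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} falls short of a solution of the congruence subgroup problem for $\Sp(n-1,1)$. It says nothing about quotients of order divisible by $p$, and it does not apply to $\Gamma(pN)$. The restriction cannot be removed from the unitary statement on which the proof rests (Theorem \ref{thm:unitary}), by \cite{Kaz}.
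\end{remark}

\subsubsection{Strategy and novelty}
We first treat a unitary Shimura variety of signature $(n-1,1)$ and level of type $h$. Its special fiber is the union of two smooth divisors, which meet along a smooth subvariety $X^\dagger$. A Galois covering of the generic fiber of degree prime to $p$ specializes to a covering ramified only along $X^\dagger$. We use three facts about it.
\begin{enumerate}
\item The basic locus is cut out by $\lfloor n/2\rfloor$ ample divisors, so its preimage is connected.
\item Outside $X^\dagger$, the basic locus is a union of smooth affine strata of dimension at least $\min(h,n-h)\ge2$. So the preimage of $X^\dagger$ is connected too, and the inertia group is normal.
\item The reduced Rapoport--Zink space is simply connected. So the quotient by the inertia group is a quotient of a $v$-arithmetic subgroup of a definite unitary group. That group has higher rank, and its congruence subgroup property is known.
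\end{enumerate}
The inertia group itself is bounded by an intersection number with a projective line.

To pass to $G$, we note that two vectors $y,z\in W$ lie in a hermitian space over the CM field $F_0(b)\subset D$, where $b=(y,z)$. An open condition at $p$ ensures that its unitary group has level of type $h$. We deduce that the product of the reflections in $y$ and $z$ is killed by $\varphi$ when $y$ and $z$ are close away from $p$. This gives the centrality of the relevant quotient of the congruence kernel.

Several ingredients have earlier models. The link between supersingular points, $p$-arithmetic groups and fundamental groups goes back to Ihara \cite{Iha} for modular curves. Our Hasse invariants imitate those of the height stratification of K3 surfaces \cite{GK}. The equations in \S\ref{sec:strata} are of the kind used by Lusztig \cite{Lus} for unitary Coxeter varieties. The reduction to centrality is due to Bass, Milnor and Serre \cite{BMS,Ser}, and proving centrality through the action on a sphere is an idea of Kneser \cite{Kne}.

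\subsection{Notation and terminology}
\begin{itemize}
\item The prime $p$ is odd, $k=\overline\F_p$, and $O$ is the ring of Witt vectors of $k$, with Frobenius $\sigma$. Throughout, $n\ge5$ and $2\le h\le n-2$.
\item A \emph{$p'$-group} is a finite group of order prime to $p$.
\item We write $\A_f$ for the finite ad\`eles of $F_0$, and $\A_f^w$ when the place $w$ is omitted.
\item A scheme is \emph{simply connected} if it is connected and all its finite \'etale coverings are trivial.
\item We pass freely to perfections of $k$-schemes. This affects neither the topology, nor \'etale coverings, nor affineness. Over a perfect ring $R$, $p$-divisible groups are equivalent to Dieudonn\'e modules that are finite projective over the Witt ring of $R$ (Gabber; see \cite[\S6]{Lau}). We use the covariant theory, with operators $\mathbf F$ and $\mathbf V$.
\end{itemize}

We will use the following case of the congruence subgroup property in higher rank. Centrality is due to Rapinchuk and Tomanov, see \cite[\S9.5]{PlR}. The vanishing of the metaplectic kernel is in \cite{PrR}.

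\begin{theorem}\label{thm:csp}
Let $H/F_0$ be the special unitary group of a hermitian space over a quadratic extension, or the isometry group of a hermitian space over a quaternion algebra, of dimension at least $5$. Let $w$ be a finite place with $\operatorname{rank}_{F_{0,w}}H\ge2$, and let $U\subset H(\A_f^w)$ be a compact open subgroup. Then the profinite completion of $H(F_0)\cap U$ is $U$.
\end{theorem}

\section{Rapoport--Zink space and its coverings}

\subsection{Rapoport--Zink space}\label{sec:RZ}
Consider a $p$-divisible group $\mathcal G$ of height $2n$ over an $O$-scheme, with an action of $\Z_{p^2}$ of signature $(1,n-1)$ and a compatible polarization $\lambda$. We say that it has \emph{type $h$} if $\ker\lambda\subset\mathcal G[p]$ has order $p^{2h}$. Give $\mathcal G^\vee$ the action for which $\lambda$ is linear. Let $\cJ\subset\Lie\mathcal G$ and $\cJ'\subset\Lie\mathcal G^\vee$ be the eigenspaces of rank one. Then $\lambda$ and $p\lambda^{-1}$ induce maps
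\[
\alpha:\cJ\to\cJ',\qquad\beta:\cJ'\to\cJ,\qquad\beta\alpha=p.
\]
The zero loci of $\alpha$, of $\beta$, and of both are denoted by the superscripts $\bullet$, $\circ$ and $\dagger$.

Let $\cN=\cN_n^{[h]}$ be the Rapoport--Zink space of supersingular objects of type $h$, as in \cite[\S2.1]{CHZ}. We recall its description from \cite{Cho}, with the form rescaled. There is a hermitian $\Q_{p^2}$-space $C$ of dimension $n$ with the following property. On $C\otimes_{\Z_{p^2}}O$ put $\tau=1\otimes\sigma^2$, and extend the form $\{\,,\}$ linearly in the first variable and $\sigma$-linearly in the second. For an $O$-lattice $A$ put $A^\vee=\{x\mid\{x,A\}\subset O\}$, so that $A^{\vee\vee}=\tau A$. Then by \cite[Proposition 2.4]{Cho},
\begin{equation}\label{eq:points}
\cN(k)=\{(A,B)\mid pB\subset A\overset h\subset B,\quad B^\vee\overset1\subset A,\quad A^\vee\overset1\subset B\}.
\end{equation}
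The superscripts are colengths, and $A$ and $B$ are the degree zero parts of the Dieudonn\'e modules of $\mathcal G$ and $\mathcal G^\vee$. We have
\begin{equation}\label{eq:J}
\cJ=A/\tau^{-1}B^\vee,\qquad\cJ'=B/\tau^{-1}A^\vee,
\end{equation}
with $\alpha$ induced by the inclusion and $\beta$ by $p$. Thus $\cN^\bullet$ is given by $A\subset A^\vee$, and $\cN^\circ$ by $pB\subset B^\vee$.

A \emph{vertex lattice} is a lattice $\Lambda\subset C$ with $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. We identify it with $\Lambda\otimes O$. Its type $t(\Lambda)=\dim\Lambda^\vee/\Lambda$ is congruent to $h+1$ modulo $2$. Call $\Lambda$ \emph{upper} if $t(\Lambda)>h$ and \emph{lower} if $t(\Lambda)<h$. Chains of vertex lattices are the simplices of the Bruhat--Tits building of $\SU(C)$, which is contractible.

\begin{proposition}[{\cite[Theorem 1.1, Lemma 2.7]{Cho}}]
The scheme $\cN_\red$ is the locally finite union of smooth irreducible projective varieties $Y_\Lambda$, indexed by the vertex lattices. In \eqref{eq:points}, $Y_\Lambda$ is defined by $B\subset\Lambda^\vee$ if $\Lambda$ is upper, and by $A\subset\Lambda$ if $\Lambda$ is lower.
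\end{proposition}

Duality identifies $\cN_n^{[h]}$ with $\cN_n^{[n-h]}$. It divides the form by $p$, and sends $(A,B)$ to $(pB,A)$ and $\Lambda$ to $p\Lambda^\vee$. It exchanges upper with lower and $\circ$ with $\bullet$, and it preserves our assumption on $h$.

\begin{lemma}\label{lem:inc}\hfill
\begin{enumerate}
\item If $\Lambda$ is upper, then $Y_\Lambda\subset\cN^\circ$. If $\Lambda$ is lower, then $Y_\Lambda\subset\cN^\bullet$.
\item Let $\Lambda\subset\Lambda'$. If both are upper, then $Y_{\Lambda'}\subset Y_\Lambda$. If both are lower, then $Y_\Lambda\subset Y_{\Lambda'}$.
\item Fix $z\in\cN(k)$ and consider the $\Lambda$ with $z\in Y_\Lambda$. The upper ones, if any, have a largest element. The lower ones, if any, have a smallest element. Each upper one is contained in each lower one.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=(A,B)\in Y_\Lambda$ with $\Lambda$ upper. Then $pB\subset\Lambda\subset B^\vee\subset A$. With duality, this gives (1) and the last assertion of (3). Part (2) is clear. If $z\in Y_\Lambda\cap Y_{\Lambda'}$ with both lattices upper, then
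\[
\Lambda+\Lambda'\subset B^\vee\overset{h+1}\subset B\subset(\Lambda+\Lambda')^\vee.
\]
So $\Lambda+\Lambda'$ is an upper vertex lattice whose stratum contains $z$. The lower case is dual.
\end{proof}

\subsection{The Bruhat--Tits strata}\label{sec:strata}
For an $\F_{p^2}$-vector space $R$, we call a subspace of $R_k$ \emph{rational} if it is $\tau$-stable.

\begin{lemma}\label{lem:cyclic}
Let $U\subset R_k$ satisfy $\dim(U\cap\tau U)=\dim U-1$. Let $R_0$ be the largest rational subspace of $U$. Then $U/R_0$ has a basis of the form $u,\tau u,\dots,\tau^ju$.
\end{lemma}
\begin{proof}
Put $U_i=U\cap\tau^{-1}U\cap\dots\cap\tau^{-i}U$. Then $U_i/U_{i+1}$ embeds in $\tau^{-i}(U/U_1)$, which is a line. If $U_i=U_{i+1}$, then $U_i$ is rational and hence equals $R_0$. So $U_j/R_0$ is a line for $j=\dim U/R_0-1$. For $u\in U_j\setminus R_0$, the vectors $u,\dots,\tau^ju$ lie in $U$. They are independent modulo $R_0$ by the maximality of $R_0$.
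\end{proof}

Let $\Lambda$ be upper, of type $t=h+1+2m$. The form $p\{\,,\}$ induces a nondegenerate hermitian form on $\Lambda^\vee/\Lambda$. In an orthonormal basis it is $[u,u']=\sum_a u_a(u'_a)^p$. Put $E=B^\vee/\Lambda$ and $U=A/\Lambda$. By \eqref{eq:points}, up to perfection,
\begin{equation}\label{eq:flags}
Y_\Lambda=\{(E,U)\mid\dim E=m,\ \dim U=m+1,\ E\subset U\cap\tau U,\ [E,U]=0\}.
\end{equation}
Here $Y_\Lambda\cap\cN^\dagger$ is given by $[U,U]=0$. Let $Y_\Lambda^*$ be the complement of the $Y_{\Lambda'}$ with $\Lambda'\supsetneq\Lambda$ upper. It is the open set where $E$ contains no nonzero rational subspace. Put
\[
S_\Lambda=Y_\Lambda^*\setminus\cN^\dagger.
\]
For lower lattices, define $S_\Lambda$ by duality.

\begin{proposition}\label{prop:strata}\hfill
\begin{enumerate}
\item Every $S_\Lambda$ is smooth, affine and irreducible, of dimension at least $2$.
\item Every $Y_\Lambda$ is simply connected.
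\item If $t(\Lambda)=h+1$, there is a morphism $\PP^1\to Y_\Lambda$ on which $\cJ'\otimes\cJ^{-1}$ has degree $p^a(p+1)$ for some $a\ge0$. In particular $Y_\Lambda$ meets $\cN^\dagger$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\Lambda$ is upper. Put
\[
f_d=\sum_a u_a^{p^{2d-1}+1},\qquad P=\{f_1=\dots=f_m=0\}\subset\PP^{t-1}.
\]
Let $P^*\subset P$ be the open set where $u,\tau u,\dots,\tau^mu$ are independent. The coefficients of $\mathrm df_d$ are the $p$-th powers of the coordinates of $\tau^{d-1}u$. Hence $P^*$ is smooth of dimension $t-1-m=m+h$. Its complement lies in the finitely many rational subspaces of dimension $m$, so
\begin{equation}\label{eq:codim}
\dim(P\setminus P^*)\le m-1.
\end{equation}

For $d\ge1$ we have $[u,\tau^{d-1}u]=f_d$ and $[\tau^du,u]=f_d^p$. Therefore
\[
u\longmapsto E=\langle\tau u,\dots,\tau^mu\rangle,\quad U=\langle u,\dots,\tau^mu\rangle
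\]
maps $P^*$ to $Y_\Lambda$. This identifies the perfections of $P^*$ and $Y^*_\Lambda$. For $m=0$ that is obvious. For $m\ge1$, independence gives $\bigcap_{i<m}\tau^{-i}E=\langle\tau u\rangle$, which is not rational. So the image lies in $Y_\Lambda^*$, and this intersection recovers $u$. Conversely, at a point of $Y_\Lambda^*$ we have $U=E+\tau^{-1}E$, and Lemma \ref{lem:cyclic} applied to $E$ provides $u$.

Under this identification $S_\Lambda$ becomes $P^*\cap\{f_{m+1}\ne0\}$. On $P\setminus P^*$ the vector $\tau^mu$ is a combination of $u,\dots,\tau^{m-1}u$, so $f_{m+1}$ vanishes there. Hence $S_\Lambda$ corresponds to the affine variety $P\cap\{f_{m+1}\ne0\}$. Since it is open in $Y_\Lambda$, this proves (1).

For (2), cut $P$ by a general linear subspace of codimension $m+h-2$. As $h\ge2$, the section misses $P\setminus P^*$ by \eqref{eq:codim}. It is thus a smooth complete intersection surface, and is simply connected \cite[XII, 3.5]{SGA2}. Given a connected finite \'etale covering of $P^*$, its restriction to a general such section is connected by Bertini's theorem \cite[Theorem 1.1]{FL}. So $P^*$ and $Y_\Lambda^*$ are simply connected. Then so is the normal variety $Y_\Lambda$.

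In (3) we have $m=0$, and $Y_\Lambda$ is $\PP^h$ up to perfection. By \eqref{eq:J}, $\cJ=U=\cO(-1)$ and $\cJ'^{\otimes p^2}=\Lambda^\vee/A^\vee=\cO(p)$. So $\cJ'\otimes\cJ^{-1}$ has degree $1+1/p$ on a line. Compose the line with a sufficiently high power of Frobenius. The section $\alpha$ has a zero on it.
\end{proof}

\begin{lemma}\label{lem:edge}
If $\Lambda\subset\Lambda'$, then $Y_\Lambda\cap Y_{\Lambda'}$ is nonempty and connected.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:inc}(2), we may assume that $\Lambda$ is upper and $\Lambda'$ is lower. Then $R=\Lambda'/\Lambda$ is totally isotropic of dimension at least $m+1$. In \eqref{eq:flags}, the intersection consists of all $(E,U)$ with $U\subset R_k$ and $E\subset U\cap\tau U$.

It contains the rational flags in $R_k$. These lie in one connected component, because $E$ may move freely in a rational $U$, and $U$ may move freely above a rational $E$. The same component contains all points with $U$ rational.

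Suppose that $U$ is not rational. By Lemma \ref{lem:cyclic},
\[
U=R_0\oplus\langle u,\dots,\tau^ju\rangle,\qquad E=U\cap\tau U=R_0\oplus\langle\tau u,\dots,\tau^ju\rangle.
\]
Let $u$ vary over the vectors of $R_k$ for which $u,\dots,\tau^ju$ are independent modulo $R_0$. This gives an irreducible family in the intersection. Taking $u$ general in a rational subspace of dimension $m+1$ containing $R_0$, we obtain a member with $U$ rational.
\end{proof}

\begin{proposition}\label{prop:simply}
The scheme $\cN_\red$ is simply connected.
\end{proposition}
\begin{proof}
It is connected by Lemma \ref{lem:edge}, since the building is connected. Let $\mathcal E\to\cN_\red$ be a finite \'etale covering. It is trivial on each $Y_\Lambda$. Let $\mathcal E(\Lambda)$ be its set of sections there. For $\Lambda\subset\Lambda'$, agreement on $Y_\Lambda\cap Y_{\Lambda'}$ defines a bijection $\mathcal E(\Lambda)\simeq\mathcal E(\Lambda')$.

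The three strata attached to a chain $\Lambda\subset\Lambda'\subset\Lambda''$ have a common point, by Lemmas \ref{lem:inc}(2) and \ref{lem:edge}. So the bijections satisfy the cocycle condition and define a local system on the building. It is trivial. Hence each section over one stratum extends uniquely to a family $(s_\Lambda)$ that agrees along all edges.

By Lemma \ref{lem:inc}(3), the lattices whose strata pass through a given point span a connected subgraph. So the $s_\Lambda$ agree at every point. The unions $\bigcup_\Lambda s_\Lambda(Y_\Lambda)$ are closed by local finiteness. They form a finite partition of $\mathcal E$, so they are also open, and each has degree one over $\cN_\red$.
\end{proof}

\section{Shimura varieties and Hasse invariants}

\subsection{Integral models}\label{sec:models}
In \S\S\ref{sec:models}--\ref{sec:unitary} we use the following data. Let $F$ be a CM extension of $F_0\neq\Q$ in which $p$ is unramified. Let $v\mid p$ be a place of $F_0$, inert in $F$, with $F_{0,v}=\Q_p$. Let $V$ be a hermitian $F$-space of signature $(n-1,1)$ at one real place and positive definite at the others. Let $\Xi\subset V$ be a lattice that is a vertex lattice of type $h$ at $v$ and is self-dual at the other places above $p$. Let $K_\Xi(N)\subset\mathrm U(V)(\A_f)$ be its principal congruence subgroup of level $N$, and put
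\[
\Delta(N)=\SU(V)(F_0)\cap K_\Xi(N).
\]
Let $V'$ be the totally definite hermitian space that differs from $V$, among the finite places, exactly at $v$.

For $N$ prime to $p$ and sufficiently divisible, let $\cM(N)$ be the model of Rapoport, Smithling and Zhang \cite{RSZ}, constructed at this level in \cite[\S4]{Cho}. We base change to $O$, using an identification $\mathbb C\simeq\overline{O[1/p]}$ under which the indefinite place induces $v$. We also fix the auxiliary CM abelian scheme in the moduli problem. The model has the following properties. See \cite[\S\S3--4]{Cho}, and also \cite{Gor} for (M3) and \cite[Theorem 6.30]{RZ} for (M4).

\begin{enumerate}
\item[(M1)] The scheme $\cM(N)$ is flat and projective over $O$, and the transition maps are finite \'etale. There is a compatible system of connected components $\cX(N)$ whose complex fibers are the ball quotients with fundamental group $\Delta(N)$.
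\item[(M2)] It carries a polarized abelian scheme $\cA$ with $O_F$-action, whose classifying map is finite. The group $\cA[v^\infty]$ has type $h$. The eigenspaces of $\Lie\cA$ at the other places above $p$ have rank $0$ or $n$.
\item[(M3)] The special fiber is the sum of the smooth Cartier divisors $\cM^\bullet$ and $\cM^\circ$. The model is smooth outside $\cM^\dagger$. At a closed point of $\cM^\dagger$, its completed local ring is $O[[x,y,t_1,\dots,t_{n-2}]]/(xy-p)$, where $x$ and $y$ represent $\alpha$ and $\beta$.
\item[(M4)] The reduced locus where $\cA[v^\infty]$ is supersingular, called the \emph{basic locus}, is a finite disjoint union of quotients
\[
\Delta'_g(N)\backslash\cN_\red,\qquad\Delta'_g(N)=\mathrm U(V')(F_0)\cap gK^v_\Xi(N)g^{-1},\quad g\in\mathrm U(V)(\A_f^v).
\]
This is compatible with $N$ and with the $p$-divisible groups.
\end{enumerate}

The group $\Delta'_g(N)$ is torsion-free and acts freely on $\cN_\red$ and on the set of vertex lattices. It lies in $\SU(V')$. Indeed, as $v$ is inert, the determinant of an element is a unit of relative norm one. It is thus a root of unity congruent to $1$ modulo $N$.

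We write $\cX=\cX(N)$, and we let $X$ be its special fiber and $X^b\subset X$ its basic locus.

\subsection{Equations for the basic locus}

\begin{proposition}\label{prop:hasse}
The line bundle $\omega=(\cJ\otimes\cJ')^{-1}$ is ample on $X$. The set $X^b$ is the common zero locus of $\lfloor n/2\rfloor$ sections of positive powers of $\omega$.
\end{proposition}
\begin{proof}
We work on the perfection. The Dieudonn\'e module of $\cA$ is a sum of eigenspaces $M_\phi$, and $\mathbf F:M_\phi\to M_{\sigma\phi}$ has constant colength. Dividing its determinant by the corresponding power of $p$ gives $\det(M_\phi/p)^{\otimes p}\simeq\det(M_{\sigma\phi}/p)$. So all these determinants are torsion. Away from $v$, each eigenspace of $\Lie\cA$ is $0$ or $M_\phi/p$. At $v$, one is $\cJ$, and the other is the quotient of some $M_\phi/p$ by the dual of $\cJ'$. Hence $\omega$ agrees up to torsion with the Hodge line bundle $\det(\Lie\cA)^{-1}$, which is ample by (M2).

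Let $M_0\oplus M_1$ be the Dieudonn\'e module of $\cA[v^\infty]$. Put $M=M_0$, $M'=\mathbf VM_1$ and $\tau=\mathbf V^{-1}\mathbf F$. Then $\cJ=M/M'$ and $\tau M'\subset M$. We define closed subsets $X=Z_1\supset Z_2\supset\cdots$ such that
\begin{equation}\label{eq:ind}
p\tau^{i-1}M\subset M'\quad\text{on }Z_i.
\end{equation}
This holds for $i=1$. If it holds for $i$, then on $Z_i$ we have
\[
p\tau^iM\subset\tau M'\subset M,\qquad p\tau^iM'\subset p\tau^{i-1}M\subset M'.
\]
So $p\tau^i$ induces a $\sigma^{2i}$-linear endomorphism of $\cJ$, that is, a section $a_i$ of $\cJ^{1-p^{2i}}$ on $Z_i$. Let $Z_{i+1}$ be its zero locus.

At a point of $Z_i\setminus Z_{i+1}$, the operator $p\tau^i$ preserves $M$ and is not topologically nilpotent. So the least slope of $\tau$ is $-1/i$. At a point of $\bigcap_iZ_i$, all slopes are nonnegative by \eqref{eq:ind}. The polarization makes the slopes symmetric about $0$, and a slope $-1/i$ has multiplicity at least $i$. Hence the first case requires $i\le n/2$, and the second case is the basic one. Thus $X^b=Z_{\lfloor n/2\rfloor+1}$.

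The sets $Z_i$ depend only on the isocrystal. The same construction for the dual group therefore gives sections $a_i'$ of $\cJ'^{1-p^{2i}}$ on $Z_i$ with the same zero loci. The product $a_ia_i'$ is a section of $\omega^{p^{2i}-1}$. A power of it descends from the perfection and, since $\omega$ is ample, extends to $X$. These extensions, for $i\le n/2$, cut out $X^b$.
\end{proof}

\section{Tame coverings of unitary Shimura varieties}

\subsection{Specialization and connectedness}
Let $\varphi:\Delta(N)\to Q$ be a surjection onto a $p'$-group. It defines a connected $Q$-torsor on the geometric generic fiber of $\cX$. This descends to the fraction field of a finite extension $O'$ of $O$, with uniformizer $\varpi$. Let $\wt\cX$ be the normalization of $\cX_{O'}$ in it. Write $\wt X$, $\wt X^\dagger$ and $\wt X^b$ for the reduced preimages of $X$, $X^\dagger$ and $X^b$. Since $\wt\cX$ is connected and proper over $O'$, the scheme $\wt X$ is connected.

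\begin{lemma}\label{lem:tame}
After enlarging $O'$, the map $\wt\cX\to\cX_{O'}$ is \'etale outside $X^\dagger$. At a closed point of $\wt X^\dagger$, the completed local ring of $\wt\cX$ has the form
\[
O'[[x',y',t_1,\dots,t_{n-2}]]/(x'y'-\varpi^c),
\]
where $x'^d$ and $y'^d$ are unit multiples of $x$ and $y$, for some $d$ prime to $p$. The stabilizer of the point in $Q$ is $\mu_d$, acting by $(x',y',t)\mapsto(\zeta x',\zeta^{-1}y',t)$. In particular, $\wt X^\dagger$ is smooth of dimension $n-2$, and the stabilizer is constant on each of its connected components.
\end{lemma}
\begin{proof}
By Abhyankar's lemma, we may enlarge $O'$ so that the map is \'etale at the generic points of $X$. By purity, it is then \'etale outside $X^\dagger$ \cite[X, \S3]{SGA1}.

At a closed point of $X^\dagger$, after rescaling $x$, the completed local ring of $\cX_{O'}$ is $R=O'[[x,y,t]]/(xy-\varpi^e)$. This is the ring of $\mu_e$-invariants in the regular ring
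\[
R_1=O'[[x_1,y_1,t]]/(x_1y_1-\varpi),\qquad x=x_1^e,\quad y=y_1^e.
\]
The map $\Spec R_1\to\Spec R$ is a $\mu_e$-torsor outside $V(x,y)$. The preimage of $V(x,y)$ has codimension two, so by purity our $Q$-torsor is trivial on its complement. The descent datum is a homomorphism to $Q$ from the \'etale quotient of $\mu_e$. If its image is $\mu_d$, the lemma holds with $x'=x_1^{e/d}$ and $y'=y_1^{e/d}$.
\end{proof}

We use two standard facts about an irreducible projective variety $T$.
\begin{enumerate}
\item[(C1)] The common zero locus of $r$ sections of powers of an ample line bundle is nonempty if $r\le\dim T$, and connected if $r<\dim T$ \cite[Theorem 2.1]{FL}.
\item[(C2)] If $\dim T\ge2$, the complement of a nonempty affine open subset is nonempty and connected \cite[II, \S6]{Har}.
\end{enumerate}

\begin{proposition}\label{prop:conn}
The schemes $\wt X^b$ and $\wt X^\dagger$ are nonempty and connected.
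\end{proposition}
\begin{proof}
We have $\lfloor n/2\rfloor\le n-2$. So Proposition \ref{prop:hasse} and (C1) show that $\wt X^b$ meets each irreducible component of $\wt X$ in a nonempty connected set. They also show that $\wt X^b$ meets every component of $\wt X^\dagger$. By Lemma \ref{lem:tame}, two irreducible components of $\wt X$ that meet have a component of $\wt X^\dagger$ in common. As $\wt X$ is connected, so is $\wt X^b$.

Next, let $X_j\subset X^b$ be the union of $X^b\cap X^\dagger$ and the images of the $Y_\Lambda$ with $|t(\Lambda)-h|\le j$. These sets are closed. We have $X_0=X^b\cap X^\dagger$, and $X_j=X^b$ for large $j$. By Lemma \ref{lem:inc} and (M4), $X_j\setminus X_{j-1}$ is a disjoint union of open and closed copies of the varieties $S_\Lambda$ with $|t(\Lambda)-h|=j$.

Let $\wt X_j$ be the preimage of $X_j$. The covering is \'etale over $X_j\setminus X_{j-1}$. By Proposition \ref{prop:strata}(1), $\wt X_j\setminus\wt X_{j-1}$ is a disjoint union of irreducible affine varieties of dimension at least two. By (C2), the boundary of each of them is nonempty and lies in a single connected component of $\wt X_{j-1}$. Hence $\pi_0(\wt X_{j-1})=\pi_0(\wt X_j)$.

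It follows that $\wt X^b\cap\wt X^\dagger$ is nonempty and connected. It meets every component of $\wt X^\dagger$, so $\wt X^\dagger$ is connected.
\end{proof}

\subsection{Finite quotients of unitary lattices}\label{sec:unitary}

\begin{theorem}\label{thm:unitary}
Let $N$ be prime to $p$. The kernel of any homomorphism $\varphi$ from $\Delta(N)$ to a $p'$-group contains $\Delta(pN')$ for some $N'$ prime to $p$.
\end{theorem}
\begin{proof}
In this proof $N'$ runs over the multiples of $N$ prime to $p$. After enlarging $N$, we may assume that $Q=\varphi(\Delta(N'))$ is independent of $N'$. We first show that
\begin{equation}\label{eq:order}
|Q|\ \text{ divides }\ p+1.
\end{equation}

By Lemma \ref{lem:tame} and Proposition \ref{prop:conn}, all points of $\wt X^\dagger$ have the same stabilizer $I$. So $I$ is a cyclic normal subgroup of $Q$, and $\wt\cX/I\to\cX_{O'}$ is an \'etale $Q/I$-torsor. The connected scheme $X^b$ is a single quotient $\Delta'_g(N)\backslash\cN_\red$. By Proposition \ref{prop:simply}, the restriction of the torsor to $X^b$ comes from a homomorphism
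\[
\rho:\Delta'_g(N)\to Q/I.
\]

Since $n\ge5$, the space $V'_v$ has Witt index at least two. By Theorem \ref{thm:csp}, $\rho$ extends continuously to $\SU(V')(\A_f^v)\cap gK_\Xi^v(N)g^{-1}$. The factors of this group at the other places above $p$ are hyperspecial. They are generated by pro-$p$ subgroups, so $\rho$ kills them. Hence $\rho$ is trivial on $\Delta'_g(N')$ for some $N'$, and the torsor is trivial on the basic locus of $\cX(N')$. But $\Delta(N')\to Q/I$ is surjective, so this torsor is connected by Proposition \ref{prop:conn}. Therefore $Q=I$.

Thus $Q$ is cyclic, say of order $d$. The scheme $X^\dagger$ is smooth and connected. Let $T$ be the component of $X^\circ$ containing it. Over $T\setminus X^\dagger$ we have a $\mu_d$-torsor, totally ramified along $X^\dagger$. By Kummer theory there is a rational function on $T$ whose divisor is $cX^\dagger+dD'$, with $c$ prime to $d$. So $d$ divides the degree of
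\[
\cO_T(X^\dagger)=\cJ'\otimes\cJ^{-1}
\]
on every curve mapping to $T$. Proposition \ref{prop:strata}(3) gives $d\mid p^a(p+1)$, which proves \eqref{eq:order}.

Finally, let $\theta:\Delta(N)\to\mu_{p+1}(\F_{p^2})$ be the determinant of the action on $\Xi_v^\vee/\Xi_v$. By strong approximation, it is surjective on every $\Delta(N')$. Apply \eqref{eq:order} to the pair $(\varphi,\theta)$. For some $N'$, the image of $\Delta(N')$ under this pair has order at most $p+1$, so it projects isomorphically onto $\mu_{p+1}$. Hence $\varphi$ is trivial on $\Delta(N')\cap\ker\theta\supset\Delta(pN')$.
\end{proof}

\section{Quaternionic reflections}

We return to the notation of \S\ref{sec:setup}. We regard $W$ as a right $D$-space, with $(ya,zb)=\bar a(y,z)b$. For $y\in W$ with $(y,y)\ne0$, define the reflection
\[
r_y\in G(F_0),\qquad r_y(u)=u-2y\frac{(y,u)}{(y,y)}.
\]
Fix $x\in L$ such that $m=(x,x)$ is a unit at all places above $p$. For an integer $M$ put
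\[
\Omega(M)=\{y\in x+ML\mid(y,y)=m\}.
\]
Call $b\in O_D$ \emph{good} if, at every place $w\mid p$, the ring $O_{F_0,w}[b]$ is the unramified quadratic extension of $O_{F_0,w}$ and $m^2-\Nrd(b)$ is a unit. This depends only on $b$ modulo $p$.

At an odd place where $D$ splits, Morita equivalence identifies hermitian $O_D$-lattices with symplectic lattices. So they have orthogonal bases and are classified by the valuations of the diagonal entries.

\begin{proposition}\label{prop:pair}
Let $N$ be prime to $p$, and let $\varphi:\Gamma(N)\to Q$ be a homomorphism to a $p'$-group. There is an integer $M$ prime to $p$ with the following property. If $y,z\in\Omega(M)$ and $(y,z)$ is good, then $r_yr_z\in\ker\varphi$.
\end{proposition}
\begin{proof}
Choose a multiple $N_1$ of $2mN|Q|$ in $\Z$, prime to $p$, such that $D$ is split and $L$ is unimodular at all places not dividing $pN_1$. We take for $M$ a large power of $N_1$.

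Put $g=r_yr_z$. Then $g-1=r_y(r_z-r_y)$ maps $L$ into $(M/m^2)L$. So for $M$ large, independently of $y$ and $z$, we have $g\in\Gamma(N)$. We may also assume that at each $w\mid N_1$ the root
\begin{equation}\label{eq:root}
g^{1/|Q|}=\exp(|Q|^{-1}\log g)
\end{equation}
converges and is congruent to $1$ modulo $N$ on $L_w$.

\emph{Step 1: a unitary group containing $g$.} Put
\[
b=(y,z),\qquad F=F_0(b),\qquad R=O_{F_0}[b],\qquad\delta=m^2-\Nrd(b).
\]
Since $D$ is totally definite and $b$ is good, $F$ is a CM extension of $F_0$ in which all places above $p$ are inert. Also $\delta\ne0$, so $W_2=yD\oplus zD$ is a nondegenerate plane. At a place where $\delta$ is a unit, $yO_{D,w}\oplus zO_{D,w}$ is unimodular, hence an orthogonal direct summand of $L_w$.

Let $\Sigma$ consist of the places above $p$, together with the places $w\nmid N_1$ where $\delta$ is a unit and $R_w$ is not \'etale over $O_{F_0,w}$. This is a finite set. By weak approximation and the Gram--Schmidt process, $W_2^\perp$ has an orthogonal basis $e_3,\dots,e_n$ that is a basis of $L_w\cap W_{2,w}^\perp$ for all $w\in\Sigma$. Put
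\[
\Xi_R=yR\oplus zR\oplus e_3R\oplus\dots\oplus e_nR,\qquad V=\Xi_R\otimes_RF.
\]
The form takes values in $F$ on $V$, and $V\otimes_FD=W$. So $V$ has the signatures required in \S\ref{sec:models}, and $H=\SU(V)$ is a subgroup of $G$. Both $r_y$ and $r_z$ preserve $V$ and have determinant $-1$ on it. Hence $g\in H(F_0)$.

Let $U_w\subset H(F_{0,w})$ be the group of elements that preserve $L_w$ and act trivially on $L_w/NL_w$. For $w\in\Sigma$ we have $L_w=\Xi_{R,w}\otimes_{R_w}O_{D,w}$, and therefore
\begin{equation}\label{eq:contain}
\SU(\Xi_{R,w})\subset U_w.
\end{equation}
Above $p$, the lattice $\Xi_R$ agrees with $\Xi=\Xi_RO_F$. It is a vertex lattice of type $h$ at $v$ and is self-dual at the other places above $p$. So $H(F_0)\cap\Gamma(N)$ contains $\Delta(N')$ for some $N'$ prime to $p$.

By Theorem \ref{thm:unitary} and strong approximation, the restriction of $\varphi$ to $H(F_0)\cap\Gamma(N)$ extends to a continuous homomorphism $\prod_wU_w\to Q$. Let $\varphi_w$ be its restriction to $U_w$. It suffices to show that $\varphi_w(g)=1$ for every finite place $w$.

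\emph{Step 2: the local factors.} If $w\mid N_1$, then the element \eqref{eq:root} lies in $U_w$. So $g$ is a $|Q|$-th power in $U_w$, and $\varphi_w(g)=1$.

Let $w\nmid N_1$, with residue field $\kappa$ of characteristic $\ell$. Then $\ell$ is odd and does not divide $|Q|$, so $\varphi_w$ kills every pro-$\ell$ subgroup. There are three cases.

\begin{enumerate}
\item \emph{$\delta$ is not a unit.} The characteristic polynomial of $g$ on $V$ is
\[
(T-1)^{n-2}\bigl(T^2-(2-4\delta/m^2)T+1\bigr).
\]
So $g$ is unipotent modulo $w$ on $L_w$, and it topologically generates a pro-$\ell$ group.

\item \emph{$\delta$ is a unit and $R_w$ is \'etale.} Then $g$ lies in $\SU(yR_w\oplus zR_w)\simeq\SL_2(O_{F_0,w})$, acting trivially on $W_2^\perp$. This group is contained in $U_w$ and is generated by pro-$\ell$ subgroups.

\item \emph{$\delta$ is a unit and $R_w$ is not \'etale.} Then $w\in\Sigma$ and $w\nmid p$. The ring $R_w$ is local with residue field $\kappa$, on which the involution is trivial, and $\Xi_{R,w}$ is unimodular. Reduction gives a homomorphism
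\[
\SU(\Xi_{R,w})\to\SO_n(\kappa)
\]
with pro-$\ell$ kernel. It is surjective, because the source contains the special orthogonal group of the $O_{F_0,w}$-span of an orthogonal basis. The image of $g$ is a product of reflections in two vectors of the same norm $m$, so it has trivial spinor norm. The spinor kernel in $\SO_n(\kappa)$ is generated by unipotent elements. Hence its preimage is generated by pro-$\ell$ subgroups. It lies in $U_w$ by \eqref{eq:contain}.
\end{enumerate}
In each case $\varphi_w(g)=1$.
\end{proof}

\begin{corollary}\label{cor:comm}
With $\varphi$ and $M$ as above, $r_x\gamma r_x\gamma^{-1}\in\ker\varphi$ for all $\gamma\in\Gamma(pM)$.
\end{corollary}
\begin{proof}
Let $w\mid p$ have residue field $\F_q$. Since $q^2-q>q+1$, some element of $\F_{q^2}\setminus\F_q$ has norm different from $m^2$. Lift it to $b_w\in O_{D,w}$. As $n-h\ge2$, there is a vector $e\in L_w$ of norm $1$ orthogonal to $x$. Choose $c\in O_{D,w}$ with $\Nrd(c)=m-\Nrd(b_w)/m$. Then $z_w=xb_w/m+ec$ has norm $m$, and $(x,z_w)=b_w$. The orthogonal complements of $x$ and $z_w$ in $L_w$ are isometric, so an automorphism of $L_w$ carries $x$ to $z_w$.

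By strong approximation, there is $\gamma'\in\Gamma(M)$ such that $z=\gamma'x$ is congruent to $z_w$ modulo $p$ for all $w\mid p$. Then $(x,z)$ is good. For $\gamma\in\Gamma(pM)$, the element $(\gamma x,z)$ is congruent to $(x,z)$ modulo $p$, so it is good too. All three vectors lie in $\Omega(M)$. Hence
\[
r_x\gamma r_x\gamma^{-1}=r_xr_{\gamma x}=(r_xr_z)(r_{\gamma x}r_z)^{-1}
\]
lies in $\ker\varphi$ by Proposition \ref{prop:pair}.
\end{proof}

\section{Centrality and the proof of the main theorem}\label{sec:proof}

Let $\widehat G$ be the completion of $G(F_0)$ with respect to its arithmetic subgroups. Strong approximation gives an exact sequence
\[
1\to\cC\to\widehat G\to G(\A_f)\to1,
\]
where the profinite group $\cC$ is the congruence kernel. A homomorphism $\varphi$ from $\Gamma(N)$ to a finite group extends to the closure of $\Gamma(N)$ in $\widehat G$. We have $\varphi(\cC)=\varphi(\Gamma(N'))$ for all sufficiently divisible $N'$.

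Let $\cC_0\subset\cC$ be the intersection of the kernels of all such $\varphi$ with $N$ prime to $p$ and values in a $p'$-group. Put $\overline\cC=\cC/\cC_0$. Theorem \ref{thm:main} follows from the next statement.

\begin{theorem}
The group $\overline\cC$ has order at most $2$.
\end{theorem}
\begin{proof}
An element of $G(F_0)$ that preserves $L\otimes\Z_p$ conjugates some $\Gamma(N')$ with $p\nmid N'$ into any given $\Gamma(N)$ with $p\nmid N$. So it normalizes $\cC_0$ and acts on $\overline\cC$. This applies to $r_x$. Every element of $\cC$ lies in the closure of $\Gamma(pM)$, for every $M$. By Corollary \ref{cor:comm}, $r_x$ acts trivially on $\overline\cC$.

Let $w\nmid p$ be a finite place where $D$ splits, so that $G_w=G(F_{0,w})\simeq\Sp_{2n}(F_{0,w})$. Let $U_0\subset G(\A_f^w)$ be the stabilizer of $L+r_xL$. The kernel of the action of $G(F_0)\cap U_0$ on $\overline\cC$ is a normal subgroup containing the noncentral element $r_x$. It has finite index by the normal subgroup theorem of Margulis \cite{Mar}. By Theorem \ref{thm:csp}, it contains $\Gamma_U=G(F_0)\cap U$ for some open subgroup $U\subset U_0$.

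The preimage $E\subset\widehat G$ of $G_w\times U$ is open, so $\Gamma_U$ is dense in it. Hence $\overline\cC$ is central in $E/\cC_0$. For any finite quotient $A$ of $\overline\cC$, we obtain a topological central extension
\[
1\to A\to E_A\to G_w\times U\to1
\]
in which $\Gamma_U$ is dense.

By Moore and Matsumoto \cite{Moo,Mat}, the universal topological central extension of $G_w$ has kernel $\mu(F_{0,w})$, the group of roots of unity. Let $A_w$ be the image of this kernel in $A$. Then $E_A/A_w$ splits continuously over $G_w$. The splitting is unique because $G_w$ is perfect, so its image is a closed normal subgroup. Let $P$ be the quotient by this subgroup. It is a profinite extension of $U$ by $A/A_w$, in which $\Gamma_U$ is dense. By Theorem \ref{thm:csp}, the profinite completion of $\Gamma_U$ is $U$. Hence $P=U$ and $A=A_w$.

So $|A|$ divides $|\mu(F_{0,w})|$ for all but finitely many $w$. By the Chebotarev density theorem, it divides $|\mu(F_0)|=2$.
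\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), apply Theorem \ref{thm:main} to the action on the cosets, since a symmetric group on fewer than $p$ letters is a $p'$-group.

By Theorem \ref{thm:main}, the pro-$\ell$ completion of $\Gamma(N)$ maps onto the maximal pro-$\ell$ quotient of $K(N)$ with kernel of order at most $2$. The kernel is trivial for odd $\ell$. Almost all local factors of $K(N)$ are perfect. Each remaining factor at a place $w\nmid\ell$ has a finite maximal pro-$\ell$ quotient, and each factor at $w\mid\ell$ is $\ell$-adic analytic. This gives (2).

The group $K(N)^{\mathrm{ab}}$ is finite and $\Gamma(N)$ is finitely generated. So (3) follows from (2) by abelianizing.
\end{proof}

\end{document}
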